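\documentclass[12pt,oneside,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\av}[1]{\left\langle{#1}\right\rangle}
\newcommand{\Lat}{\mathcal{L}}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[The fourth moment with arbitrary parameters]{The fourth moment of the Hurwitz and Lerch zeta functions with arbitrary parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the fourth moment of the Hurwitz zeta function $\zeta(s,\alpha)$ on the critical line which is uniform in the real shift $\alpha$ and needs no Diophantine hypothesis. It describes the whole transition between the growth $T(\log T)^4$ at rational shifts and the Gaussian growth $2T(\log T)^2$ predicted by Heap and Sahay, and it identifies exactly the shifts for which their prediction is correct. We do the same for the two-parameter Lerch zeta function, where infinitely many other constants occur, even at algebraic parameters.
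\end{abstract}

\maketitle

\section{Introduction}

The moments of the Riemann zeta function,
\[ M_k(T)=\int_T^{2T}\left|\zeta\left(\tfrac12+it\right)\right|^{2k}\,dt, \]
have been evaluated asymptotically for just two positive values of $k$: by Hardy and Littlewood \cite{HL} for $k=1$, and by Ingham \cite{Ingham}, who showed that $M_2(T)\sim T(\log T)^4/2\pi^2$. In general one expects growth like $T(\log T)^{k^2}$ \cite{KS}, an exponent which reflects the Euler product.

This paper is about what happens when the Euler product is deformed away. For $0<\alpha\leqs1$, let $\zeta(s,\alpha)$ be the continuation of $\sum_{j\geqs0}(j+\alpha)^{-s}$, and put
\[ M_k(T;\alpha)=\int_T^{2T}\left|\zeta\left(\tfrac12+it,\alpha\right)\right|^{2k}\,dt. \]
Rane \cite{Rane} proved that $M_1(T;\alpha)\sim T\log T$ for every $\alpha$, so the fourth moment is the first even moment whose leading term can detect the arithmetic of the shift. For a fixed reduced fraction $a/q$, Andersson \cite{Andersson} and Sahay \cite{Sahay} showed that
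\begin{equation}\label{eqn: rational}
M_2(T;a/q)\sim\frac{T(\log T)^4}{2\pi^2\psi(q)},\qquad \psi(q)=q\prod_{p\mid q}\Big(1+\frac1p\Big).
\end{equation}
Sahay conjectured that for rational $\alpha$ and all $k>0$,
\begin{equation}\label{eqn: sahay}
M_k(T;\alpha)\sim c_k(\alpha)T(\log T)^{k^2},\qquad c_k(\alpha)>0.
\end{equation}
Here $\zeta(s,\alpha)$ is a combination of Dirichlet $L$-functions; see Hagen \cite{Hagen} for sharp unconditional bounds on the moments of their products. For irrational shifts, Heap and Sahay \cite{HS} expect the moments of a complex Gaussian.

\begin{conjecture}[Heap--Sahay]\label{conj: HS}
Let $k$ be a positive integer. If $\alpha$ is an algebraic irrational of degree at least $k$, and also for almost all $\alpha$, we have $M_k(T;\alpha)\sim k!\,T(\log T)^k$.
\end{conjecture}

They proved the upper bound $M_2(T;\alpha)\ll T(\log T)^2$ when $\alpha$ has irrationality exponent less than $3$. Since $M_2(T;\alpha)$ is continuous in $\alpha$, there must be a transition between this behaviour and (\ref{eqn: rational}). Our first result describes it completely. We write $u_+=\max(u,0)$.

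\begin{theorem}\label{thm: hurwitz}
Fix $\eta>0$. For $\eta\leqs\alpha\leqs1$, let $a/q$ be the last convergent to $\alpha$ with $q\leqs(\log T)^5$, and let
\[ \ell=\min\left\{\log T,\ \log|\alpha-a/q|^{-1}\right\}. \]
Then, as $T\to\infty$, uniformly in $\alpha$,
\[ M_2(T;\alpha)\sim 2T(\log T)^2+\frac{T}{2\pi^2\psi(q)}\Big\{2\ell^4-(2\ell-\log T)_+^4\Big\}. \]
\end{theorem}

For instance, (\ref{eqn: rational}) persists for growing $q$ (and $a/q\geqs\eta$) exactly as long as $\psi(q)=o((\log T)^2)$. When $q=1$ and $\ell\leqs\frac12\log T$, the second term is $T\ell^4/\pi^2$, which matches the fourth pseudomoment of length $e^\ell$ computed by Conrey and Gamburd \cite{CG}. For a fixed shift, we have the following criterion.

\begin{theorem}\label{thm: criterion}
Let $0<\alpha<1$ be irrational, and let $q_j$ be the denominators of its convergents. Then $M_2(T;\alpha)=o(T(\log T)^4)$ and
\[ \liminf_{T\to\infty}\frac{M_2(T;\alpha)}{T(\log T)^2}=2. \]
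Further, $M_2(T;\alpha)\sim2T(\log T)^2$ if and only if
\begin{equation}\label{eqn: cf}
\log q_{j+1}=o\big(\sqrt{\psi(q_j)}\big)\qquad(j\to\infty).
\end{equation}
\end{theorem}

The dividing line thus lies deep inside the Liouville numbers. Condition (\ref{eqn: cf}) holds for $\sum_j10^{-j!}$, as well as for every irrational of finite irrationality exponent, so the case $k=2$ of Conjecture~\ref{conj: HS} is included.

By H\"older's inequality and Rane's theorem, Theorem~\ref{thm: criterion} shows that for every irrational $\alpha$ there is a sequence of heights along which $M_k(T;\alpha)\asymp_k T(\log T)^k$ for $0<k\leqs2$. Hence (\ref{eqn: sahay}) is false for \emph{every} irrational $\alpha$ and every $0<k\leqs 2$ other than $k=1$. In this range, that confirms a suggestion of Heap recorded in \cite{Sahay}.

Both theorems come from a formula for the Lerch zeta function
\[ \zeta(s,\alpha,\beta)=\sum_{j\geqs0}\frac{e(j\beta)}{(j+\alpha)^s},\qquad e(u)=e^{2\pi iu}, \]
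which reduces to $\zeta(s,\alpha)$ when $\beta=1$. Its mean square is known \cite{GLS}, and for $\alpha=1$ its fourth moment has been studied to the right of the critical line (see, for example, \cite{Cernigova}). Let $M_2(T;\alpha,\beta)$ denote its fourth moment on the critical line over $[T,2T]$. Throughout, a \emph{pair} means a pair $(m,n)$ of coprime positive integers. With $\|\cdot\|$ the distance to the nearest integer, we set
\[ \theta=\theta(m,n)=\|m\alpha-n\beta\|,\qquad \omega=\omega(m,n)=\log\min\Big\{\frac{T}{mn},\frac{mn}{T\theta^2}\Big\}, \]
where the second entry is $+\infty$ if $\theta=0$.

\begin{theorem}\label{thm: lerch}
Fix $0<\eta<1/2$. Uniformly for $\alpha\in[\eta,1]$ and $\beta\in[\eta,1-\eta]\cup\{1\}$, we have as $T\to\infty$,
\[ M_2(T;\alpha,\beta)\sim T\big\{2(\log T)^2+R\big\},\qquad R=\sum_{(m,n)=1}\frac{\omega(m,n)_+^2}{mn}. \]
\end{theorem}

In words, the fourth moment exceeds its Gaussian value by one term for each rational line passing close to $(\alpha,\beta)$. When $\alpha=\beta=1$ every $\theta$ vanishes, and we recover Ingham's theorem. For fixed parameters the outcome is as follows.

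\begin{theorem}\label{thm: fixed}
Let $0<\alpha,\beta\leqs1$ be fixed. If both are rational, with least common denominator $q$, then $M_2(T;\alpha,\beta)\sim T(\log T)^4/(2\pi^2\psi(q))$.

Otherwise, at most one pair satisfies $m\alpha-n\beta\in\Z$. Put $\kappa=1/(mn)$ if there is one, and $\kappa=0$ if not. Then $M_2(T;\alpha,\beta)=o(T(\log T)^4)$ and
\[ \liminf_{T\to\infty}\frac{M_2(T;\alpha,\beta)}{T(\log T)^2}=2+\kappa. \]
This lower limit is a limit if and only if
\begin{equation}\label{eqn: dioph}
\log\frac1{\max(\|q\alpha\|,\|q\beta\|)}=o\big(\sqrt{\psi(q)}\big)\qquad(q\to\infty).
\end{equation}
\end{theorem}

So the obvious analogue of Conjecture~\ref{conj: HS} for the Lerch zeta function is false, even with algebraic parameters. For example, $(\alpha,\beta)=(\sqrt2-1,2\sqrt2-2)$ gives the constant $5/2$. We should say that our method does not reach $k>2$, and that it does not prove the Gaussian value distribution conjectured in \cite{HS}.

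The proof of Theorem~\ref{thm: lerch} is elementary. We begin, as Heath-Brown \cite{HB} did for $\zeta(s)$, with an approximate functional equation for a power of the modulus. This leads to counting near-solutions of $x_1y_1=x_2y_2$ with $x_i\in\alpha+\Z$ and $y_i\in\beta+\Z$, that is, small values of an inhomogeneous quadratic form of signature $(2,2)$. That such counts consist of a volume term together with the contributions of exceptional rational subspaces is familiar from Eskin, Margulis and Mozes \cite{EMM}, Marklof \cite{Marklof}, and Margulis and Mohammadi \cite{MM}. Their theorems need Diophantine hypotheses, and we do not use them. Instead we fix $x_2$ and $y_1$, and sum over a planar lattice. The volume term accounts for the square of the mean square, and the short lattice vectors produce $R$. The point which makes the argument uniform is that the error terms, though they may be much larger than $(\log T)^2$, are always small compared to $(\log T)^2+R$.

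In Section~\ref{sec: lerch} we reduce Theorem~\ref{thm: lerch} to a mean value estimate, Proposition~\ref{prop: main}. Section~\ref{sec: dioph} contains the Diophantine lemmata, and Section~\ref{sec: main} proves the proposition. In Section~\ref{sec: evaluation} we evaluate $R$ and deduce the other three theorems.

\section{Proof of Theorem~\ref{thm: lerch}}\label{sec: lerch}

From now on $\alpha,\beta$ are as in Theorem~\ref{thm: lerch}, $T$ is large, and
\[ L=\log T,\qquad W=L^2+R. \]
All estimates are uniform in $\alpha$ and $\beta$, but may depend on $\eta$ and on the smooth weights chosen below. Unless stated otherwise, $x$ runs over the positive elements of $\alpha+\Z$, and $y$ over those of $\beta+\Z$. Summing over $y$ first, and then using partial summation, we have for $Y\geqs2$,
\begin{equation}\label{eqn: hyperbola}
\sum_{xy\leqs Y}1=Y\log Y+O(Y),\qquad \sum_{xy\leqs Y}\frac1{xy}=\tfrac12(\log Y)^2+O(\log Y).
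\end{equation}

By a \emph{cutoff} we mean a smooth function $U:[0,\infty)\to\R$ which is constant near $0$ and vanishes on $[2,\infty)$. We associate to it the sum
\[ D_U(\tau)=\sum_{x,y}\frac{U(xy/\tau)}{\sqrt{xy}}\,e\Big(\tau\log\frac{\tau}{xy}-\tau+xy-\frac18\Big). \]
Fix a cutoff $V$ such that $V(u)+V(1/u)=1$. Then $V=1$ on $[0,1/2]$, and $V(1)=1/2$.

\begin{lemma}\label{lem: afe}
For large $t=2\pi\tau$, we have $|\zeta(\frac12+it,\alpha,\beta)|^2=2\Re D_V(\tau)+O(1)$.
\end{lemma}

\begin{proof}
Let $H(s)=\zeta(s,\alpha,\beta)\zeta(1-s,\alpha,-\beta)$. Then $H(1-\overline s)=\overline{H(s)}$, and $H=|\zeta|^2$ on the critical line. Also, $H$ grows polynomially in vertical strips, uniformly in our range of parameters. The functional equations of Lerch and Hurwitz (see \cite[Chapter~2]{LG} and \cite[Theorem~12.6]{Apostol}) state that for $\Re s>1$,
\[ \zeta(1-s,\alpha,-\beta)=\frac{\Gamma(s)}{(2\pi)^s}\sum_{0\neq y\in\beta+\Z}\frac{e(\alpha y)\,e^{-\frac{\pi is}2\sgn y}}{|y|^s}. \]
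Since $(x-\alpha)(y-\beta)\in\Z$, we have $e((x-\alpha)\beta+\alpha y)=e(xy)$. Hence, for $\Re s=3/2$ and $\Im s$ large,
\[ H(s)=X(s)\sum_{x,y}\frac{e(xy)}{(xy)^s}+O(e^{-\Im s}),\qquad X(s)=\frac{\Gamma(s)e^{-\pi is/2}}{(2\pi)^s}. \]

Let $\widetilde V(z)=-z^{-1}\int_0^\infty V'(u)u^z\,du$ be the Mellin transform of $V$. It is odd, decays rapidly in vertical strips, and has only one pole, at $0$, with residue $1$. Put $s=\frac12+it$, and integrate $H(s+z)\widetilde V(z)$ around the rectangle $|\Re z|\leqs1$, $|\Im z|\leqs t^{1/3}$. The two vertical sides give complex conjugate contributions, so
\[ H(s)=2\Re\frac1{2\pi i}\int_{1-it^{1/3}}^{1+it^{1/3}}H(s+z)\widetilde V(z)\,dz+O(1). \]
On this segment, Stirling's formula gives
\[ X(s+z)=e\big(\tau\log\tau-\tau-\tfrac18\big)\tau^z+O(|z|^2). \]
The error contributes $O(1)$. Extending the integral to the whole line and applying Mellin inversion completes the proof.
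\end{proof}

Let $w\geqs0$ be a smooth function of mass one supported in $[1/8,1/2]$. For a function $f$ of $\tau$, write $\av f=\int f(Tv)w(v)\,dv$. The heart of the paper is the following proposition.

\begin{proposition}\label{prop: main}
For every fixed cutoff $U$,
\[ \av{|D_U|^2}=U(1)^2L^2+\tfrac12U(0)^2(L^2+R)+o(W). \]
\end{proposition}

Let us deduce Theorem~\ref{thm: lerch}. Write $D_V=D_1+D_2$, corresponding to the cutoffs $V_1(u)=V(4u)$ and $V_2=V-V_1$. Every term of $D_1$ has $xy\leqs\tau/2$, so the derivative of its phase is $\log(\tau/xy)\geqs\log2$. Repeated integration by parts therefore gives $\av{D_1}\ll1$ and $\av{D_1^2}\ll1$. As $V_1(0)=1$ and $V_1(1)=0$, the proposition yields
\begin{equation}\label{eqn: D1}
\av{(L+2\Re D_1)^2}=L^2+2\av{|D_1|^2}+O(L)=2L^2+R+o(W).
\end{equation}

Every term of $D_2$ has $xy\asymp T$. Its phase is stationary at $\tau=xy$, where it equals $-1/8$ and has second derivative $1/xy$. By stationary phase, the average of this term is $V_2(1)w(xy/T)/T+O(T^{-2})$. So $\av{D_2}=L/2+O(1)$ by (\ref{eqn: hyperbola}). As $V_2(0)=0$ and $V_2(1)=1/2$, the proposition gives $\av{|D_2|^2}=L^2/4+o(W)$, and hence
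\[ \av{|D_2-L/2|^2}=o(W). \]

By Lemma~\ref{lem: afe}, then, $|\zeta|^2$ differs from $L+2\Re D_1$ by a function of mean square $o(W)$. From (\ref{eqn: D1}) and the triangle inequality in $L^2$,
\[ \av{|\zeta(\tfrac12+2\pi i\tau,\alpha,\beta)|^4}=(1+o(1))(2L^2+R). \]
Theorem~\ref{thm: lerch} follows on approximating the indicator function of $[1/2\pi,1/\pi]$ from above and below by constant multiples of such weights $w$.

\section{Diophantine lemmata}\label{sec: dioph}

A \emph{box} is a set $[M,2M)\times[N,2N)$, where $M,N\in\{1,2,4,\dots\}$. The \emph{weight} of a set of pairs is $\sum1/mn$, and the weight of a set of points $(x,y)$ is $\sum1/xy$.

Given a rational point $(a/q,b/q)$ with $\gcd(a,b,q)=1$, we write
\begin{gather*}
\delta_1=\alpha-a/q,\qquad\delta_2=\beta-b/q,\\
x_0=\max(1,T|\delta_1|),\qquad y_0=\max(1,T|\delta_2|),\qquad\Lambda=\Big(\log\frac T{x_0y_0}\Big)_+.
\end{gather*}
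We let $\Gamma_q$ be the lattice of $(m,n)\in\Z^2$ with $am\equiv bn\pmod q$. It has index $q$.

\begin{lemma}\label{lem: count}
For $A,B\geqs1$, the number of pairs in $\Gamma_q$ with $m\leqs A$ and $n\leqs B$ is
\begin{equation}\label{eqn: count}
\frac{6AB}{\pi^2\psi(q)}+O\big(q(A+B)\log(2\min(A,B))\big).
\end{equation}
Suppose that $q\leqs L^5$. Then the pairs of $\Gamma_q$ in a box with $M,N\geqs L^{20}$ have weight $\asymp1/\psi(q)$. If also $\Lambda\geqs\sqrt L$, the pairs with $m,n\geqs e^{\Lambda/8}$ contribute $\gg\Lambda^4/\psi(q)$ to $R$. In particular, whatever the size of $\Lambda$,
\begin{equation}\label{eqn: Lambda}
\Lambda^4/\psi(q)\ll W.
\end{equation}
\end{lemma}

\begin{proof}
The point $r(m',n')$ lies in $\Gamma_q$ exactly when $am'\equiv bn'$ modulo $q/(r,q)$. So the number of points of $\Gamma_q\cap r\Z^2$ in the rectangle is
\[ \frac{AB\,(r,q)}{r^2q}+O\Big(\frac{A+B}r+q\Big). \]
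We get (\ref{eqn: count}) by M\"obius inversion over $r\leqs\min(A,B)$, since
\begin{equation}\label{eqn: mobius}
\sum_{r\geqs1}\frac{\mu(r)(r,q)}{r^2q}=\frac6{\pi^2\psi(q)}.
\end{equation}
The assertion about boxes follows at once.

Now let $\Lambda\geqs\sqrt L$, and consider the pairs of $\Gamma_q$ for which $m/y_0$ and $n/x_0$ both lie in $[e^{\Lambda/8},e^{\Lambda/4}]$. This region contains $\gg\Lambda^2$ boxes, all with $M,N\geqs L^{20}$. For these pairs, $\theta\leqs(mx_0+ny_0)/T\leqs mn/T$. Hence $\omega=\log(T/mn)\geqs\Lambda/2$, which gives the lower bound. Finally, (\ref{eqn: Lambda}) is trivial when $\Lambda<\sqrt L$.
\end{proof}

There is at most one rational point with $q\leqs L^5$ and $|\delta_1|,|\delta_2|\leqs L^{-30}$. We call it the \emph{centre}, and for the rest of this section $q,\Lambda$, etc.\ refer to it. If there is no centre, we put $q=1$ and $\Lambda=0$. We say that a pair is \emph{resonant} if
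\[ mn\leqs TL^{-100}\qquad\text{and}\qquad\theta\leqs L^5\sqrt{mn/T}. \]

\begin{lemma}\label{lem: boxes}
The boxes containing resonant pairs can be divided into three classes, with the following properties.
\begin{itemize}
\item A \emph{single} box contains just one resonant pair.
\item In a \emph{sparse} box, the resonant pairs have weight $\ll L^{-5}$.
\item \emph{Major} boxes occur only if there is a centre. In such a box, the resonant pairs lie in $\Gamma_q$ and have weight $\ll1/q$, and
\begin{equation}\label{eqn: major}
M|\delta_1|+N|\delta_2|\leqs2L^{10}\sqrt{MN/T}\leqs2L^{-40}.
\end{equation}
\end{itemize}
Consequently, every major box satisfies
\begin{equation}\label{eqn: strip}
L^{-20}x_0^2/T\ll N/M\ll L^{20}T/y_0^2,
\end{equation}
so that $\log(N/M)$ lies in a fixed interval of length $O(\Lambda+\log L)$.
\end{lemma}

\begin{proof}
We use a theorem of Blichfeldt \cite{Blichfeldt} in the following form: if the points of a lattice inside a symmetric convex body in $\R^2$ or $\R^3$ span the space, then their number is $\ll$ the volume of the body divided by the covolume of the lattice.

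Take a box with at least two resonant pairs, and put $\epsilon=2L^5\sqrt{MN/T}\leqs2L^{-45}$. Each resonant pair in it gives an integer point $(m,n,l)$ of the body
\[ |m|\leqs2M,\qquad|n|\leqs2N,\qquad|m\alpha-n\beta-l|\leqs\epsilon. \]
If the integer points of this body span $\R^3$, there are $\ll MN\epsilon$ of them, and the box is sparse.

Otherwise, as distinct pairs are linearly independent, they span a plane $am-bn=ql$ for some coprime triple $a,b,q$ with $q\geqs1$. In the notation attached to this triple, they are the points of $\Gamma_q$ with $|m|\leqs2M$, $|n|\leqs2N$ and $|m\delta_1-n\delta_2|\leqs\epsilon$. Their number is therefore
\[ \ll\frac{MN}q\min\Big(1,\frac\epsilon{M|\delta_1|+N|\delta_2|}\Big). \]
So the box is sparse unless $q\leqs L^5$ and (\ref{eqn: major}) holds. In that case $(a/q,b/q)$ is the centre, and the box is major.

Finally, (\ref{eqn: major}) and $M,N\leqs T$ give $Mx_0+Ny_0\ll L^{10}\sqrt{MNT}$, which is (\ref{eqn: strip}).
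\end{proof}

\begin{lemma}\label{lem: weight}
The pairs with $mn\leqs T$ and $\theta\leqs L^5\sqrt{mn/T}$ have weight $\ll W^{3/4}$. They include all pairs with $\omega\geqs0$.
\end{lemma}

\begin{proof}
The second statement is clear. The pairs with $TL^{-100}<mn\leqs T$ have weight $\ll L\log L$. The single and sparse boxes contribute $O(1)$, and there are $\ll L(\Lambda+\log L)$ major boxes. So the total is $\ll L\log L+L\Lambda/q$. By (\ref{eqn: Lambda}), we have $\Lambda/q\ll W^{1/4}$, and $L\leqs W^{1/2}$.
\end{proof}

For each point $(x,y)$ with $xy\leqs T$, consider the planar lattice
\[ \Lat(x,y)=\{(ny/T,\ ny-mx):m,n\in\Z\}, \]
whose covolume is $c=xy/T$. Choose a shortest nonzero vector $\mathbf v$, with $n\geqs0$, and put $d=c/|\mathbf v|$. Thus $d$ is the distance between neighbouring lattice lines parallel to $\mathbf v$. Minkowski's theorem gives
\begin{equation}\label{eqn: mink}
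|\mathbf v|\ll\sqrt c\ll d.
\end{equation}
We call $(x,y)$ \emph{bad} if $c\leqs L^{-110}$ and $d\geqs L^{-6/5}$.

\begin{lemma}\label{lem: bad}
The bad points have weight $\ll W^{19/20}$. Further, if $m,n$ denote the integers defining $\mathbf v$, then
\[ \sum_{\substack{(x,y)\text{ bad}\\n>x}}\frac{d^2\log^2(1/c)}{xy}\ll R. \]
\end{lemma}

\begin{proof}
For a bad point, $n\leqs L^{6/5}x$ and $|ny-mx|\leqs L^{6/5}c\leqs L^{-108}$. Since $x,y\geqs\eta$, it follows that $(m,n)$ is a pair and that $ny\asymp mx$. Writing $u=x/n$, we have
\begin{equation}\label{eqn: badfacts}
u\geqs L^{-6/5},\qquad xy\asymp u^2mn,\qquad\theta=|ny-mx|\leqs L^{6/5}c.
\end{equation}
The pair determines $ny-mx$ modulo $1$, and hence exactly. So the bad points belonging to a given pair lie on one line, and their values of $u$ differ by nonzero integers.

The bad points with $u>L$ therefore have weight $\ll\sum_{mn\leqs T}(Lmn)^{-1}\ll L$. Those with $\min(x,y)\leqs L^{20}$ have weight $\ll L\log L$. For the rest, (\ref{eqn: badfacts}) gives $mn\ll TL^{-107}$ and $\theta\ll L^{16/5}mn/T$, so the pair is resonant; also $m,n\gg L^{19}$. Such pairs in single or sparse boxes have total weight $\ll L^{-3}$, and each pair accounts for bad points of weight $\ll L^{12/5}/mn$. Thus these boxes contribute $O(1)$.

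Suppose then that $(m,n)$ lies in a major box. The numbers $X=q(x-\delta_1)$ and $Y=q(y-\delta_2)$ are integers, congruent to $a$ and $b$ modulo $q$. By (\ref{eqn: major}),
\[ |nY-mX|\leqs q\big(|ny-mx|+m|\delta_1|+n|\delta_2|\big)<1. \]
Hence $(X,Y)=g(n,m)$ for an integer $g\asymp qu$. This $g$ is coprime to $q$, and $qL^{-6/5}\ll g\ll L^6$.

For given $g$, the conditions $g\mid X$ and $g\mid Y$ fix $x-\alpha$ and $y-\beta$ modulo $g$. As $x,y>L^{20}$, such points have weight $\ll g^{-2}$ in each dyadic range of $x$ and $y$. Since $x/y\asymp N/M$, only $O(L(\Lambda+\log L))$ ranges occur. Summing over $g$, we find that the bad points have total weight
\[ \ll L\log L+L\Lambda\min(1,L^{6/5}/q)\ll L\log L+L^{7/5}\Lambda q^{-1/3}\ll W^{19/20}, \]
where we used (\ref{eqn: Lambda}) and $q^{-1/3}\ll\psi(q)^{-1/4}$.

For the second claim, note that each pair has at most one bad point with $u<1$. For this point, $d\leqs c/(ny/T)=u$, so $d^2/xy\ll1/mn$. Also, (\ref{eqn: badfacts}) shows that $T/mn$ and $mn/(T\theta^2)$ are both $\gg L^{-12/5}/c$. Hence $\omega(m,n)\geqs\frac12\log(1/c)$, and the claim follows.
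\end{proof}

\section{Proof of Proposition~\ref{prop: main}}\label{sec: main}

\subsection{Reduction to lattice sums}\label{subs: reduction}
For $u\geqs0$ and $z\in\R$, let
\[ \Omega(u,z)=\int U(u/v)^2w(v)e((u-v)z)\,dv. \]
This function is smooth, vanishes for $u\geqs1$, and decays rapidly in $z$ together with its derivatives. Also $\Omega(0,0)=U(0)^2$. For $p=(p_1,p_2)\in\R^2$, define
\[ F(p)=\begin{cases}p_1^{-1}\Omega(p_1,p_2/p_1)&\text{if }p_1>0,\\0&\text{otherwise,}\end{cases}\qquad G(p)=\frac1{|p|(1+|p|)^2}. \]
Then $F$ is smooth away from the origin, and Fourier inversion in $z$ gives $\iint F=U(1)^2$. When $0<p_1\leqs1$, we have $1+|p_2/p_1|\asymp|p|/p_1\gg1+|p|$. Hence, for $p_1>0$,
\begin{equation}\label{eqn: Fbound}
|F(p)|+|p|\,|\nabla F(p)|\ll\frac{p_1}{|p|}G(p)\leqs G(p).
\end{equation}

Opening the square, $\av{|D_U|^2}$ is the sum over $(x_1,y_1)$ and $(x_2,y_2)$ of
\begin{equation}\label{eqn: kernel}
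\frac{e(\nu-\nu')}{\sqrt{\nu\nu'}}\int U\Big(\frac\nu{Tv}\Big)U\Big(\frac{\nu'}{Tv}\Big)w(v)\,e\Big(-Tv\log\frac\nu{\nu'}\Big)\,dv,
\end{equation}
where $\nu=x_1y_1$ and $\nu'=x_2y_2$. Interchanging the two points conjugates this expression. We claim that it may be replaced by
\begin{equation}\label{eqn: term}
\frac1\nu\,\Omega\Big(\frac\nu T,z\Big)=\frac1TF\Big(\frac\nu T,\nu-\nu'\Big),\qquad z=\frac{T(\nu-\nu')}\nu,
\end{equation}
with errors whose absolute values sum to $O(1)$.

Both expressions vanish unless $\nu\leqs T$, in which case $|z|\geqs|\nu-\nu'|$. By rapid decay, the terms with $|z|>T^{1/10}$ contribute $O(1)$ in absolute value to either sum. For (\ref{eqn: term}), this remains true if $y_2$ runs over all of $\beta+\Z$, and we allow this from now on. If $|z|\leqs T^{1/10}$, then $T\log(\nu/\nu')=z+O(T^{-4/5})$, so the two expressions differ by $O(T^{-4/5}/\nu)$. For each $(x_1,y_1)$ there are $O(T^{3/5})$ such points $(x_2,y_2)$, because $\min(x_2,y_2)\ll\sqrt T$. This proves the claim.

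By (\ref{eqn: hyperbola}), the terms with $(x_1,y_1)=(x_2,y_2)$ give $\frac12U(0)^2L^2+O(L)$. Those with $x_1=x_2$ and $y_1\neq y_2$ have $|z|=T|y_1-y_2|/y_1$, and give $\ll\sum_{x_1y_1\leqs T}(x_1T)^{-1}\ll1$. When $x_1>x_2$, we write
\[ (x_1,y_1)=(x+n,y),\qquad(x_2,y_2)=(x,y+m), \]
with $n\geqs1$ and $m\in\Z$. Then $\nu/T=c+ny/T$ and $\nu-\nu'=ny-mx$. Put $F_c(p)=F(p_1+c,p_2)$ for $p_1>0$, and $F_c(p)=0$ otherwise. We have shown that
\begin{equation}\label{eqn: reduction}
\av{|D_U|^2}=\tfrac12U(0)^2L^2+2\Re\Sigma+O(L),\qquad\Sigma=\sum_{xy\leqs T}\frac c{xy}\sum_{p\in\Lat(x,y)}F_c(p).
\end{equation}

Call $p\in\Lat(x,y)$ \emph{structured} if it is a positive integer multiple of the vector given by a pair $(m,n)$ with $n\leqs x$. Let $\Sigma_1$ be the part of $\Sigma$ coming from structured points, and let $\Sigma_0$ be the rest. In view of (\ref{eqn: reduction}), Proposition~\ref{prop: main} follows from the next two lemmata.

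\subsection{The unstructured points}

\begin{lemma}
We have $\Sigma_0=\frac12U(1)^2L^2+o(W)$.
\end{lemma}

\begin{proof}
Fix $(x,y)$, and let $\mathbf v$ be given by the integers $m,n$. We first show that
\begin{equation}\label{eqn: local}
c\sum_{p\text{ unstructured}}F_c(p)=U(1)^2+O\Big(\min(1,\sqrt d)+\mathbf 1_{n>x}\,d\log\frac2c\Big).
\end{equation}

About each lattice point $p\notin\R\mathbf v$, centre a rectangle with a side of length $|\mathbf v|$ parallel to $\mathbf v$ and a side of length $d$ perpendicular to it. These rectangles have area $c$, and they tile the complement of the strip of width $d$ around $\R\mathbf v$. By (\ref{eqn: mink}) they have diameter $O(d)$, so $|p'|\asymp|p|$ for all $p'$ in the rectangle about $p$. It follows that
\begin{equation}\label{eqn: Gsum}
c\sum_{p\notin\R\mathbf v}G(p)\ll\iint G\ll1.
\end{equation}
By (\ref{eqn: Fbound}) and $c\ll d$, we have $F_c(p)\ll G(p)$ and $F_c(p)-F(p')\ll dG(p')/|p'|$. If $d\leqs1$, the integral of this last bound outside the strip is $O(d\log(2/d))$, and so is the integral of $G$ over the strip. Using (\ref{eqn: Gsum}) when $d>1$, we get in all cases
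\[ c\sum_{p\notin\R\mathbf v}F_c(p)=U(1)^2+O(\min(1,\sqrt d)). \]

We must remove the structured points from this sum. Such a point is $p=gp^*$, where $g\geqs1$, $p_1^*\leqs c$ and $|p^*|\geqs d$. So $(p_1+c)/|p|\leqs2c/d\ll\sqrt c$, and (\ref{eqn: Fbound}) gives $F_c(p)\ll\sqrt c\,G(p)$. By (\ref{eqn: Gsum}), these points contribute $\ll\sqrt c\ll\min(1,d)$.

It remains to consider the multiples of $\mathbf v$. They contribute nothing if $n=0$. If $m\geqs1$ and $1\leqs n\leqs x$, all the positive multiples are structured. In the other cases they contribute
\[ \ll c\sum_{g\geqs1}G(g\mathbf v)\ll d\log(2+1/|\mathbf v|). \]
If $m\leqs0$, then $|\mathbf v|\geqs\eta$, so $c\asymp d\asymp1$ and this is $O(1)$. If $n>x$, then $|\mathbf v|>c$, so $d<1$ and this is $O(d\log(2/c))$. This proves (\ref{eqn: local}).

We now multiply (\ref{eqn: local}) by $1/xy$ and sum. The main term is $\frac12U(1)^2L^2+O(L)$. The points with $c>L^{-110}$ give an error $\ll L(\log L)^2$, and those with $d<L^{-6/5}$ give an error $\ll L^{9/5}$. All other points are bad. By Lemma~\ref{lem: bad} and Cauchy--Schwarz, they give an error
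\[ \ll W^{19/20}+(W^{19/20}R)^{1/2}=o(W).\qedhere \]
\end{proof}

\subsection{The structured points}

\begin{lemma}
We have $\Sigma_1=\frac14U(0)^2R+o(W)$.
\end{lemma}

\begin{proof}
Here we sum over the pair $(m,n)$ last. The number $\delta=ny-mx$ lies in $n\beta-m\alpha+\Z$. For each such $\delta$, the solutions $(x,y)\in(\alpha+\Z)\times(\beta+\Z)$ form a progression with difference $(n,m)$. So $u=x/n$ runs over the elements $u\geqs1$ of a translate of $\Z$, subject to $ny=mnu+\delta>0$. The $g$th multiple of the vector contributes $\nu^{-1}\Omega(\nu/T,z)$, where
\[ \nu=(u+g)(mnu+\delta)\leqs T,\qquad z=Tg\delta/\nu,\qquad|z|\geqs g|\delta|. \]

If $|\delta|>mnu/2$, then $|z|\geqs\max(u/2,T/6u)\gg\sqrt T$. We saw in Section~\ref{subs: reduction} that such terms are negligible. Put $Y=T/mn$. The remaining terms satisfy $u(u+g)\leqs2Y$, so that $Y\geqs1$ and $u\leqs\sqrt{2Y}$.

Single out one $\delta$ with $|\delta|=\theta$. Every other $\delta$ has $|\delta|\geqs1/2$, and its terms are $\ll(\nu z^2)^{-1}\leqs(Tg^2\delta^2)^{-1}$. Together they contribute $\ll\sum_{mn\leqs T}\sqrt Y/T\ll L$.

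For the chosen $\delta$, every $u\geqs1$ in the progression is admissible, and $\nu=mnu(u+g)(1+O(1/u))\asymp mnu(u+g)$. Put $B=Y\theta$ and $u_0=\max(1,B)$. Then
\[ |z|\asymp\frac{Bg}{u(u+g)},\qquad\omega=\log(Y/u_0^2). \]
We claim that
\begin{equation}\label{eqn: line}
mn\sum_{u,g}\frac1\nu\,\Omega\Big(\frac\nu T,z\Big)=\tfrac14U(0)^2\omega_+^2+O(E),\qquad E=\min\Big(1+\omega_+,\frac{\sqrt Y}B\Big).
\end{equation}

The main range is $u_0\leqs u\leqs g\leqs Y/u$. It is empty unless $\omega\geqs0$, and then $E\asymp1+\omega$. Each term in it contributes
\[ \frac1{ug}\Big\{U(0)^2+O\Big(\frac{u_0}u+\frac ug+\frac{ug}Y\Big)\Big\} \]
to the left side of (\ref{eqn: line}). Each of the three errors sums to $O(1+\omega)$, and
\[ \sum_{u_0\leqs u\leqs\sqrt Y}\frac1u\Big(\log\frac Y{u^2}+O(1)\Big)=\tfrac14\omega^2+O(1+\omega). \]
The other terms are of three types.
\begin{itemize}
\item Those with $g<u$. These contribute
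\[ \ll\sum_{u\leqs\sqrt{2Y}}\frac1{u^2}\sum_{g<u}\Big(1+\frac{Bg}{u^2}\Big)^{-2}\ll\sum_{u\leqs\sqrt{2Y}}\min\Big(\frac1u,\frac1B\Big)\ll E. \]
\item Those with $g\geqs u$ and $u<B$. Here $\Omega\ll u/B$, so they contribute
\[ \ll\frac1B\sum_{u\leqs\min(B,\sqrt Y)}\log\frac{4Y}{u^2}\ll E. \]
\item Those with $g\geqs u\geqs u_0$ and $Y<ug\leqs2Y$. These contribute $\ll\sum_{u_0\leqs u\leqs\sqrt Y}1/u\ll E$.
\end{itemize}
This proves (\ref{eqn: line}).

Finally, we divide (\ref{eqn: line}) by $mn$ and sum over $mn\leqs T$. Since $\sqrt Y/B=\theta^{-1}\sqrt{mn/T}$, the pairs with $\theta>L^5\sqrt{mn/T}$ give an error $O(L^{-3})$. By Lemma~\ref{lem: weight} and Cauchy--Schwarz, the others give an error $\ll W^{3/4}+(W^{3/4}R)^{1/2}=o(W)$.
\end{proof}

This completes the proof of Proposition~\ref{prop: main}, and hence of Theorem~\ref{thm: lerch}.

\section{Proofs of Theorems~\ref{thm: hurwitz}, \ref{thm: criterion} and \ref{thm: fixed}}\label{sec: evaluation}

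\subsection{Proof of Theorem~\ref{thm: hurwitz}}
Here $\beta=1$, so $\theta=\|m\alpha\|$. Let $a/q$ be as in the theorem, and let $q'>L^5$ be the next denominator, with $q'=\infty$ if $\alpha=a/q$. Then $\delta=|\alpha-a/q|\leqs1/(qq')$. Let $R^*$ be obtained from $R$ by keeping only the pairs with $q\mid m$, and replacing $\theta$ by $m\delta$. As $\theta\leqs m\delta$ for these pairs, each term of $R^*$ is at most the corresponding term of $R$. We claim that $R=R^*+o(W)$.

By Lemma~\ref{lem: weight}, the pairs with $\omega\leqs6\log L$ contribute $o(W)$ to $R$. All other pairs have $\theta\leqs e^{-\omega}<L^{-6}$. Now $\|h\alpha\|\geqs1/(2q')$ for $0<h<q'$. So, if $M\geqs q'/4$, the number of $m\in[M,2M)$ with $\|m\alpha\|<L^{-6}$ is $\ll M(1/q'+L^{-6})\ll ML^{-5}$. The remaining pairs with $m\geqs q'/2$ thus contribute $O(L^{-1})$. If instead $m<q'/2$, then $m\delta<1/(2q)$, so $\theta<L^{-6}$ forces $q\mid m$ and $\theta=m\delta$. These terms are the same in $R$ and $R^*$, and the claim follows.

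Let $f(u,v)=(\ell-u-|v-L+\ell|)_+^2$. Unwinding the definitions and applying M\"obius inversion,
\[ R^*=\sum_{r\geqs1}\mu(r)\sum_{[r,q]\mid m}\ \sum_{r\mid n}\frac{f(\log m,\log n)}{mn}. \]
The function $f$ is at most $\ell^2$ and is unimodal in each variable. So, by partial summation, the inner double sum is
\[ \frac1{r[r,q]}\Big\{\int_0^\infty\!\!\int_0^\infty f(u,v)\,du\,dv+O\big((1+\ell)^3\log2rq\big)\Big\}. \]
The integral of $f$ over $u\geqs0$, $v\in\R$ is $\ell^4/6$, of which the part with $v<0$ is $(2\ell-L)_+^4/12$. By (\ref{eqn: mobius}), therefore,
\[ R^*=\frac{2\ell^4-(2\ell-L)_+^4}{2\pi^2\psi(q)}+O\Big(\frac{(1+\ell)^3(\log2q)^2}q\Big). \]
The main term is $\asymp\ell^4/\psi(q)$, while the error is $\ll(1+\ell^4/\psi(q))^{3/4}$. Inserting this in Theorem~\ref{thm: lerch} completes the proof.

\subsection{Proof of Theorem~\ref{thm: fixed}}
Theorem~\ref{thm: lerch} applies once $\eta$ is chosen small enough. Suppose first that $(\alpha,\beta)=(a/q,b/q)$. The pairs outside $\Gamma_q$ have $\theta\geqs1/q$, and contribute $O_q(L)$ to $R$. The pairs in $\Gamma_q$ have $\theta=0$. By (\ref{eqn: count}) and partial summation,
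\[ R\sim\frac6{\pi^2\psi(q)}\int_0^\infty\!\!\int_0^\infty(L-u-v)_+^2\,du\,dv=\frac{L^4}{2\pi^2\psi(q)}. \]

Now let $(\alpha,\beta)\notin\Q^2$. Two distinct pairs with $\theta=0$ would make $\alpha$ and $\beta$ rational. So there is at most one, and it contributes $(\kappa+o(1))L^2$ to $R$. Let $R'$ be the contribution of the other pairs. We claim that
\begin{equation}\label{eqn: upper}
R'\ll\frac{\ell^4}{\psi(q)}+o(L^2),\qquad\ell=\min\Big\{L,\ \log\frac1{\max(|\delta_1|,|\delta_2|)}\Big\},
\end{equation}
where $q,\delta_1,\delta_2$ refer to the centre, and the first term is omitted if there is none.

The pairs with $mn>TL^{-100}$ contribute $\ll L(\log L)^3$. All other pairs with $\omega>0$ are resonant, and we apply Lemma~\ref{lem: boxes}. The sparse boxes contribute $O(L^{-1})$. A single box contributes at most $L^2/MN$, and any fixed pair with $\theta\neq0$ has $\omega<0$ for large $T$. By dominated convergence, the single boxes contribute $o(L^2)$.

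For the major boxes, suppose that $x_0\geqs y_0$, the other case being symmetric. Then $x_0=Te^{-\ell}$. From (\ref{eqn: strip}) and $MN\leqs T$, we see that $\log M$, $\log(T/N)$ and $\omega_+$ are all $O(\ell+\log L)$. By Lemma~\ref{lem: count}, the boxes with $M,N\geqs L^{20}$ contribute $\ll(\ell+\log L)^4/\psi(q)$. There are $O((\ell+\log L)\log L)$ other major boxes, each of weight $\ll1/q\ll(\log L)/\psi(q)$. In total, the major boxes give $\ll\ell^4/\psi(q)+(\log L)^8$. This proves (\ref{eqn: upper}).

Since $(\alpha,\beta)\notin\Q^2$, the denominator of the centre tends to infinity with $T$. Hence $R=o(L^4)$. If (\ref{eqn: dioph}) holds, then $\ell=o(\sqrt{\psi(q)})$. Together with $\ell\leqs L$, this gives $R'=o(L^2)$, and so $M_2(T;\alpha,\beta)\sim(2+\kappa)TL^2$.

Suppose finally that (\ref{eqn: dioph}) fails. Then there are $c_0>0$ and a sequence of rational points $(a/q,b/q)$ tending to $(\alpha,\beta)$ such that
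\[ \max(|\delta_1|,|\delta_2|)\leqs\exp\big(-c_0\sqrt{\psi(q)}\big). \]
Cancelling common factors preserves this inequality, so we may assume that $\gcd(a,b,q)=1$; necessarily $q\to\infty$. We consider two heights for each of these points.

First take $T=1/\max(|\delta_1|,|\delta_2|)$. Then $\Lambda=L$ and $\psi(q)\leqs L^2/c_0^2$. The pairs supplied by Lemma~\ref{lem: count} have $m\geqs T^{1/8}$, so they are eventually all counted in $R'$. Hence $R'\gg c_0^2L^2$, and the upper limit of $M_2/(TL^2)$ exceeds $2+\kappa$.

Next take $T=\exp(q^{1/3})$. Then $q=L^3$ and $(a/q,b/q)$ is the centre, so (\ref{eqn: upper}) gives $R'=o(L^2)$. As $R'\geqs0$ for every $T$, the lower limit equals $2+\kappa$.

\subsection{Proof of Theorem~\ref{thm: criterion}}
Take $\beta=1$ in Theorem~\ref{thm: fixed}, so that $\kappa=0$. We need only check that (\ref{eqn: dioph}) and (\ref{eqn: cf}) are equivalent. Since $\|q_j\alpha\|\asymp1/q_{j+1}$, the former implies the latter.

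Conversely, assume (\ref{eqn: cf}). The integers $q$ with $\|q\alpha\|\geqs1/(2q)$ satisfy (\ref{eqn: dioph}) trivially. For any other $q$, Legendre's criterion gives $q=rq_j$ and $\|q\alpha\|=r\|q_j\alpha\|$ for some $r\geqs1$ and some $j$, which tends to infinity with $q$. As $\psi(q)\geqs\psi(q_j)$, we obtain (\ref{eqn: dioph}).

\end{document}
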